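\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\bC{\mathbb C}
\newcommand\bN{\mathbb N}
\newcommand\bP{\mathbb P}
\newcommand\bQ{\mathbb Q}
\newcommand\cO{\mathcal O}
\newcommand\cJ{\mathcal J}
\newcommand\cS{\mathcal S}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fm{\mathfrak m}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Supp}{\operatorname{Supp}}

\begin{document}
\title{Reider's birationality theorem in all dimensions}
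\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Reider's criterion for the birationality of adjoint linear systems from surfaces to complex projective manifolds of any dimension $n$. If $L$ is nef, $L^n>(n+1)^n$, and $|K_X+L|$ is not birational, then $X$ has a rational fibration whose general fibre $F$ has dimension $0<d<n$ and satisfies $L^d\cdot F<(n+1)^d$. For $n=2$ these are exactly Reider's bounds. The statement is one case of a criterion with a parameter for each dimension, and we prove that the coefficients in this criterion are optimal. Pluricanonical maps of varieties of general type are treated as an application.
\end{abstract}
\maketitle

\section{Introduction and Statement of the Problem}
\label{sec:intro}

A recurring principle in the study of adjoint linear systems is that, once $L$ has large volume, only a fibration with small fibres can prevent $|K_X+L|$ from being birational. It appears in Bombieri's work on the bicanonical map \cite{Bom}, and for surfaces it was given its sharp form by Reider. (All varieties in this paper are defined over $\bC$.)

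\begin{thm}[Reider \cite{Rei}]
\label{thm:reider}
Let $L$ be a nef divisor on a smooth projective surface $X$, with $L^2\ge 10$. If $|K_X+L|$ does not define a birational map, then $X$ has a base point free pencil of curves $F$ with $L\cdot F\le 2$.
\end{thm}

Reider's proof uses Bogomolov's instability theorem for rank two bundles on a surface. To ask for the same statement in higher dimensions, we need the following terminology.

\begin{defn}
A \textbf{fibration} of a projective variety $X$ is a dominant rational map $X\dashrightarrow B$ with irreducible general fibre. A \textbf{fibre} $F$ always means the closure in $X$ of a general fibre. We allow $B$ to be a point, and then $F=X$.
\end{defn}

\begin{problem}
\label{prob}
Find the form of Theorem \ref{thm:reider} in dimension $n$. That is, find sharp lower bounds on the degrees $L^{\dim F}\cdot F$, imposed only on fibres of fibrations, which force $|K_X+L|$ to be birational.
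\end{problem}

Our answer is the following.

\begin{thm}
\label{thm:main}
Let $X$ be a smooth projective variety of dimension $n\ge1$, and let $L$ be a nef and big $\bQ$-divisor on $X$. Let $0<a_1\le a_2\le\dots\le a_n$ be real numbers such that
\[
L^d\cdot F\ \ge\ a_d^{\,d}
\]
whenever $F$ is the fibre of a fibration of $X$ and $d=\dim F\ge 1$. If
\begin{equation}
\label{eq:sigma}
\sigma(a):=\frac{2}{a_1}+\frac1{a_2}+\dots+\frac1{a_n}<1,
\end{equation}
then $|K_X+M|$ defines a birational map for every integral divisor $M$ such that $M-L$ is pseudo-effective.
\end{thm}

Taking $a_1=\dots=a_{n-1}=n+1$ and $a_n=(L^n)^{1/n}$ gives:

\begin{cor}
\label{cor:uniform}
Let $L$ be a nef divisor on a smooth projective $n$-fold $X$, with $L^n>(n+1)^n$. If $|K_X+L|$ is not birational, then $X$ has a fibration whose fibre $F$ has dimension $0<d<n$ and satisfies $L^d\cdot F<(n+1)^d$.
\end{cor}

The bound $(n+1)^n$ cannot be lowered, because of $L=-K_{\bP^n}$. Theorem \ref{thm:main} is proved in Sections \ref{sec:method} and \ref{sec:details}. In Section \ref{sec:optimal} we show that \eqref{eq:sigma} is the weakest sufficient condition of the form $\sum c_d/a_d<1$. Section \ref{sec:examples} contains special cases, including Theorem \ref{thm:reider} and a statement about pluricanonical maps.

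Earlier work on Problem \ref{prob} falls into three groups. The criteria of Angehrn--Siu \cite{AS}, Koll\'ar \cite{Kol} and Helmke \cite{Hel} hold in every dimension, but their hypotheses concern all subvarieties through the points to be separated. In Koll\'ar's version, the place of \eqref{eq:sigma} is taken by $\sum_d 2^{1/d}d/a_d\le1$. For multiples of a Cartier divisor, Han \cite{Han} has recently obtained a birationality bound linear in $n$.

Secondly, it is known that the failure of positivity at general points produces fibrations. This was shown for Seshadri constants by Nakamaye \cite{Nak} and Hwang--Keum \cite{HK} (see also \cite{EKL,AI}), and for covering families of log canonical centres by McKernan \cite{McK}. McKernan's method is the basis of the results on varieties of large canonical volume in \cite{Tod,DiB,CJ,Lac}. So the qualitative principle is not new. What is new here is the sharp inequality, which as far as we know was not available in any dimension $n\ge3$.

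Thirdly, for toric varieties the nonvanishing of adjoint systems is a question about lattice points in convex bodies \cite{AI}, and equivariant fibrations correspond to lattice projections. The analogue of Problem \ref{prob} there is the subspace flatness conjecture of Kannan and Lov\'asz \cite{KL}, recently proved by Wang and Xue \cite{WX}. Theorem \ref{thm:main} is a statement of the same kind for varieties with no group action.

Several ideas in the proof come from elsewhere. Basis type divisors were introduced by Fujita and Odaka \cite{FO}. Bases adapted to two valuations at once are used in this way by Abban and Zhuang \cite{AZ}, and their use to produce a unique smallest centre is due to Zhuang \cite{Zhu}. Cutting down centres one after another is the method of \cite{AS,Hel}. The count of leading exponents in \S\ref{ss:count} belongs to the theory of Okounkov bodies \cite{LM}. We also recall a count of this type, with the unit simplex in place of the sets $G_l$ below, from OpenAI's 2026 preprint on Fujita's freeness conjecture; no result of that preprint is used.

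\section{Plan of the Proof of the Main Theorem}
\label{sec:method}

We begin by fixing language. Throughout, $X$ is smooth and projective of dimension $n$. A \emph{valuation} is either a positive rational multiple of $\ord_E$, for a prime divisor $E$ over $X$, or the trivial valuation, whose centre is $X$. Its log discrepancy is written $A(v)$, with $A(v)=0$ in the trivial case. A valuation is \emph{at $x$} if its centre contains $x$. An effective $\bQ$-divisor $\Delta$ is \emph{lc at $x$} if $v(\Delta)\le A(v)$ for all $v$ at $x$. In that case the centres of the valuations giving equality are the \emph{lc centres} through $x$. In particular $X$ counts as an lc centre.

We quote three results. In the last two, $\cJ$ denotes the multiplier ideal, $\Delta$ is an effective $\bQ$-divisor, $\fa$ and $\fb$ are nonzero ideals, and $c>0$.
\begin{enumerate}
\item[(A)] \cite[Proposition 1.5]{Kaw} If $\Delta$ is lc at $x$, and $Z$ and $Z'$ are lc centres through $x$, then every component of $Z\cap Z'$ through $x$ is an lc centre.
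\item[(B)] (Summation formula \cite{Tak,JM}.) On a smooth variety,
\[
\cJ\bigl(\Delta;(\fa+\fb)^c\bigr)=\sum_{\alpha+\beta=c,\ \alpha,\beta\ge0}\cJ(\Delta;\fa^\alpha\fb^\beta).
\]
\item[(C)] (Nadel vanishing \cite[\S9.4]{Laz}.) If $\fa\otimes\cO_X(G)$ is globally generated, $M$ is an integral divisor, and $M-\Delta-cG$ is ample, then
\[
H^1\bigl(X,\cO_X(K_X+M)\otimes\cJ(\Delta;\fa^c)\bigr)=0.
\]
\end{enumerate}

We will work with whole families of divisors, chosen so as to favour no point of $X$. Let $H$ be a very ample divisor.

\begin{defn}
A \textbf{weighted system} $\cS$ is a finite list of pairs $(V_j,t_j)$, where $V_j\subset H^0(X,k_jH)$ is a subspace of dimension $N_j\ge1$, $k_j\ge1$, and $t_j\in\bQ_{\ge0}$. Its \textbf{weight} is $t=\sum_jt_j$. A \textbf{divisor of type $\cS$} is a divisor
\[
\Delta=\sum_j\frac{t_j}{k_jN_j}\sum_{s\in\mathcal B_j}\dv(s)\ \sim_\bQ\ tH,
\]
where $\mathcal B_j$ is any basis of $V_j$. For a valuation $v$, put
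\[
S_j(v)=\frac1{k_jN_j}\max_{\mathcal B_j}\sum_{s\in\mathcal B_j}v(s).
\]
We call $\cS$ \textbf{lc at $x$} if every divisor of type $\cS$ is lc at $x$, that is, if
\[
\sum_jt_jS_j(v)\le A(v)\quad\text{for all $v$ at $x$.}
\]
A valuation at $x$ giving equality is then a \textbf{place} of $\cS$, and its centre is a \textbf{centre} of $\cS$.
\end{defn}

The maximum defining $S_j(v)$ is attained by any basis \emph{adapted} to $v$, meaning that each subspace $\{s: v(s)\ge\lambda\}$ is spanned by part of the basis. Any two filtrations of a finite-dimensional vector space admit a common adapted basis. This has the following consequence.

\begin{lem}
\label{lem:two}
For any two valuations $v,v'$ there is a divisor $\Delta$ of type $\cS$ with $v(\Delta)=\sum t_jS_j(v)$ and $v'(\Delta)=\sum t_jS_j(v')$. If $\cS$ is lc at $x$, then one of its centres through $x$ is contained in all the others.
\end{lem}
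\begin{proof}
For the first assertion, take bases adapted to both valuations. Hence any two centres of $\cS$ through $x$ are lc centres of a single divisor of type $\cS$. By (A), a centre through $x$ of least dimension lies in every other.
\end{proof}

Theorem \ref{thm:main} reduces to the next statement, in which $\sigma(a)$ is the sum in \eqref{eq:sigma} and is not required to be less than $1$.

\begin{thm}
\label{thm:system}
Let $0<a_1\le\dots\le a_n$, and suppose that $H^d\cdot F\ge a_d^{\,d}$ for the fibre $F$ of every fibration with $d=\dim F\ge1$. For every $\tau>\sigma(a)$ there are a weighted system $\cS$ of weight $t<\tau$ and a dense open set $U\subset X$ such that, for all $x\in U$, the system $\cS$ is lc at $x$ and has $\{x\}$ as a centre.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:system}]
Write $L\sim_\bQ P+E$ with $P$ ample and $E$ effective. Choose a rational $\eta>0$ with $\sigma(a)<1-\eta$. Then $L'=(1-\eta)L+\eta P$ is ample, and we fix a very ample multiple $H=bL'$. Since $L$ and $P$ are nef, $H^d\cdot F\ge\bigl(b(1-\eta)a_d\bigr)^d$ for all fibres $F$. So Theorem \ref{thm:system} provides $\cS$ and $U$ with $t<1/b$. The divisor
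\[
M-tH\sim_\bQ(M-L)+\eta E+(1-tb)L'
\]
is big. Write it as $P'+E'$, up to $\bQ$-linear equivalence, with $P'$ ample and $E'$ effective.

Let $x\ne y$ be points of $U'=U\smallsetminus\Supp E'$. Choose integer-valued places $v_x,v_y$ of $\cS$ with centres $\{x\},\{y\}$, and put $c=\max\{A(v_x),A(v_y)\}$. By Lemma \ref{lem:two}, a single divisor $\Delta$ of type $\cS$ has $v_x(\Delta)=A(v_x)$ and $v_y(\Delta)=A(v_y)$. For small rational $\delta>0$, consider
\[
\cJ=\cJ\bigl((1-\delta)\Delta+E';(\fm_x\fm_y)^{c\delta}\bigr).
\]
This ideal is trivial on $U'\smallsetminus\{x,y\}$, because $\Delta$ is lc on $U$. The valuations $v_x$ and $v_y$ show that it is nontrivial at $x$ and at $y$. Moreover $\fm_x\fm_y\otimes\cO_X(2H)$ is globally generated, and
\[
M-(1-\delta)\Delta-E'-2c\delta H\sim_\bQ P'+\delta(t-2c)H
\]
is ample. By (C), $H^0(X,K_X+M)$ surjects onto the sections of $K_X+M$ over the zero scheme of $\cJ$, in which $x$ and $y$ are isolated points. Thus $|K_X+M|$ separates any two points of $U'$, and so it is birational.
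\end{proof}

The system in Theorem \ref{thm:system} will be built one pair at a time. At each stage the smallest centres through general points turn out to be the fibres of a fibration. We adjoin a linear system which restricts isomorphically to these fibres, and raise its weight until the centres shrink. This gives fibres of dimensions $n=d_0>d_1>\dots>d_r=0$ and weights $t_0,\dots,t_{r-1}$. The main work is to show that, up to an arbitrarily small error,
\[
\sum_{j\le i}\frac{t_j}{d_j+1}\le\frac1{a_{d_i}}\qquad(0\le i<r).
\]
If this inequality failed, some divisor of type $\cS$ would be too singular at a general point of the $i$-th fibre to be lc. Summation by parts then bounds the total weight by $\sigma(a)$.

\section{Details of the Proof}
\label{sec:details}

There are three steps: constructing the fibrations, showing that the sections used may be altered away from the fibres, and counting orders of vanishing.

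\subsection{The fibrations}
\label{ss:fib}

\begin{prop}
\label{prop:fib}
Let $\cS$ be a weighted system which is lc at all points of a dense open set $U_0$.
\begin{enumerate}
\item There is a fibration of $X$ whose fibre through a general point $x$ is the smallest centre of $\cS$ through $x$.
\item Let $V\subset H^0(X,kH)$ have dimension at least $2$. There is $t\in\bQ_{\ge0}$ such that, for general $x$, the system obtained by adjoining $(V,t)$ to $\cS$ is lc at $x$ and has a centre through $x$ on which some nonzero element of $V$ vanishes.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The choices of bases are parametrized by a variety. By resolution of singularities, generic smoothness, generic flatness and noetherian induction, this variety is covered by the images of finitely many irreducible varieties $T$ with the following properties. Over $T$, the divisors of the basis elements have a simultaneous log resolution. Each stratum of its normal crossing divisor is smooth over $T$ with irreducible fibres. The image of each stratum in $X\times T$ is flat over $T$ with integral fibres.

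Discrepancies are constant along each $T$. On the locus where a divisor is lc, its lc centres are $X$ and the images of the strata cut out by components of log discrepancy zero. Hence there are finitely many flat families of subvarieties of $X$, with irreducible bases, such that the centres of $\cS$ meeting $U_0$ are exactly the members meeting $U_0$.

Among the families which dominate $X$, take one, $\mathcal Z$, whose members have the least dimension. A general point $x$ lies on a member of $\mathcal Z$, and on no member of a non-dominant family. By Lemma \ref{lem:two}, every member of $\mathcal Z$ through $x$ is therefore the smallest centre through $x$. Replace the base of $\mathcal Z$ by a dense locally closed subset $B$ of its image in the Hilbert scheme. The universal family over $B$ maps dominantly and generically injectively to $X$, hence birationally. This gives the required map $X\dashrightarrow B$.

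(2) Resolve in the same way, including now the bases of $V$. Write $\Delta$ for the divisor of type $\cS$ and $D$ for the divisor of type $(V,1)$. Consider the finitely many families of components $E$ on the resolutions which have $\ord_ED>0$ and dominate $X$. There is at least one, since every point of $X$ is a zero of some nonzero element of $V$. Let $t$ be the least of the corresponding numbers
\[
\frac{A(\ord_E)-\ord_E\Delta}{\ord_ED}.
\]
Then $t\ge0$, since $\cS$ is lc on $U_0$. A general point $x$ avoids the images of the non-dominant families, so every $\Delta+tD$ is lc at $x$. Also, $x$ lies on the image of some $E$ attaining the minimum. That image is a centre of the new system, and it lies in $\Supp D$.
\end{proof}

We can now describe the construction. Fix $0<\varepsilon<1$. Put $e_d=\lceil a_d^{\,d}\rceil$, and choose an integer $l$ so large that, with $p=l+n$,
\begin{equation}
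\label{eq:l}
l-e_d\ge(1-\varepsilon)p\qquad(1\le d\le n).
\end{equation}
For a subvariety $Z\subset X$, let $R_k(Z)$ be the image of $H^0(X,kH)$ in $H^0(Z,kH|_Z)$.

Let $\cS_0$ be the empty system, whose only centre is $X$. Suppose that $\cS_i=\bigl((V_j,t_j)\bigr)_{j<i}$ has been defined and is lc at general points. Let $F_i(x)$ be its smallest centre through a general point $x$. By Proposition \ref{prop:fib}(1), these are the fibres of a fibration; call their dimension $d_i$. If $d_i=0$, we stop.

Otherwise let $h_i(k)$ be the generic value of $\dim R_k(F_i(x))$. For large $k$ this is a polynomial of degree $d_i$. We can therefore choose $k_i=q_ip$, with $q_i$ an integer so large that
\begin{equation}
\label{eq:k}
\sum_{\mu=0}^{q_i-1}h_i(\mu p)\ge(1-\varepsilon)\frac{q_i\,h_i(k_i)}{d_i+1},
\qquad
\varepsilon(1-\varepsilon)^2a_1k_i\ge n+1.
\end{equation}
Choose $V_i\subset H^0(X,k_iH)$ mapping isomorphically onto $R_{k_i}(F_i(x))$ for general $x$. It suffices to arrange this for one sufficiently general fibre. Thus $N_i=h_i(k_i)\ge2$. Let $t_i$ be given by Proposition \ref{prop:fib}(2), and adjoin $(V_i,t_i)$ to obtain $\cS_{i+1}$.

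For general $x$, a place of $\cS_i$ at $x$ remains a place of $\cS_{i+1}$, so $F_{i+1}(x)\subset F_i(x)$. The inclusion is strict, because some nonzero element of $V_i$ vanishes on $F_{i+1}(x)$, while none vanishes on $F_i(x)$. The process therefore stops, with
\[
n=d_0>d_1>\dots>d_r=0.
\]

Let $U$ be a dense open set on which all these statements about general points hold. We shrink it so that, for $x\in U$ and $i<r$, we also have $H^{d_i}\cdot F_i(x)\ge a_{d_i}^{\,d_i}$ and $\dim R_k(F_i(x))=h_i(k)$ for $k\le k_i$. The system $\cS_r$ has the properties required in Theorem \ref{thm:system}, except that its weight has still to be bounded.

For the rest of this section we fix $x\in U$, write $F_j=F_j(x)$, and choose a place $v_j$ of $\cS_j$ with centre $F_j$. Thus
\begin{equation}
\label{eq:place}
A(v_i)=\sum_{j<i}t_jS_j(v_i).
\end{equation}
When working at a point $z$, we trivialize $H$ near $z$ and regard sections as functions.

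\subsection{Changing sections away from a centre}

The following lemma is a form of inversion of adjunction.

\begin{lem}
\label{lem:change}
Let $B$ be an effective $\bQ$-divisor near $z$. Let $v$ be a nontrivial valuation at $z$ with centre $F$ and with $v(B)\ge A(v)$. Let $g,g'\in\cO_{X,z}$ be nonzero, with $g|_F=g'|_F$, and let $w\in\bQ_{\ge0}$. If $B+w\dv(g)$ is lc at $z$, then so is $B+w\dv(g')$.
\end{lem}
\begin{proof}
We may assume $w>0$. Let $I$ be the ideal of $F$, and let $0<\eta<1$ be rational. Since $g\in(g')+I$, the ideal
\[
\cJ\bigl((1-\eta)B;((g')+I)^{(1-\eta)w}\bigr)
\]
is trivial at $z$. By (B), so is $\cJ((1-\eta)B;(g')^\alpha I^\beta)$ for some $\alpha,\beta\ge0$ with $\alpha+\beta=(1-\eta)w$. Hence
\[
(1-\eta)u(B)+\alpha u(g')+\beta u(I)\le A(u)
\]
for all valuations $u$ at $z$. The choice $u=v$ gives $\beta\le\eta A(v)/v(I)$, so $\alpha\to w$ as $\eta\to0$. In the limit, $u(B)+wu(g')\le A(u)$ for each $u$.
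\end{proof}

\begin{prop}
\label{prop:lifts}
Let $0\le i<r$ and $z\in F_i\cap U$. For each $j\le i$, choose a basis of $R_{k_j}(F_j)$, lift its elements in any way to $\cO_{X,z}$, and let $g_j$ be the product of the lifts. Then
\[
\Delta=\sum_{j\le i}\frac{t_j}{k_jN_j}\dv(g_j)
\]
is lc at $z$.
\end{prop}
\begin{proof}
Call $g_j$ \emph{standard} if the lifts are taken in $V_j$. Since $F_0=X$, the function $g_0$ is always standard. We show, by descending induction on $m=i+1,\dots,1$, that $\Delta$ is lc at $z$ whenever $g_j$ is standard for all $j<m$. For $m=i+1$, this says that $\cS_{i+1}$ is lc at $z$.

Assume the statement for $m+1$, where $m\ge1$. Let $g_j$ be standard for $j<m$, and let $u$ be a valuation at $z$. We must show that $u(\Delta)\le A(u)$. For $j<m$, replace the basis of $V_j$ by one adapted to both $u$ and $v_m$. This does not decrease $u(\Delta)$.

Let $B$ be the sum of the terms of $\Delta$ with $j\ne m$. By \eqref{eq:place} we now have $v_m(B)\ge A(v_m)$. Let $g$ be the standard product for the chosen basis of $R_{k_m}(F_m)$, so that $g$ and $g_m$ agree on $F_m$. By induction, $B+\frac{t_m}{k_mN_m}\dv(g)$ is lc at $z$. By Lemma \ref{lem:change} we may replace $g$ by $g_m$, and so $u(\Delta)\le A(u)$.
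\end{proof}

\subsection{Counting orders of vanishing}
\label{ss:count}

For a finite set $\Gamma\subset\bN^d$, put $\rho(\Gamma)=(d!\,\#\Gamma)^{1/d}$. For $\beta\in\bN^d$, write $|\beta|$ for the sum of its entries.

\begin{lem}
\label{lem:sets}
For nonempty finite sets $\Gamma,G\subset\bN^d$,
\[
\sum_{\beta\in\Gamma}\bigl(|\beta|+d\bigr)\ge\frac d{d+1}\,\rho(\Gamma)\,\#\Gamma,
\qquad
\rho\bigl(\Gamma+G+\{0,1\}^d\bigr)\ge\rho(\Gamma)+\rho(G).
\]
\end{lem}
\begin{proof}
The set $\Gamma+[0,1]^d$ lies in the positive orthant and has volume $\#\Gamma$. Among such sets, the integral of the sum of the coordinates is least for the simplex on which that sum is at most $\rho(\Gamma)$. The mean value on this simplex is $d\rho(\Gamma)/(d+1)$, which gives the first inequality. The second is the Brunn--Minkowski inequality for $\Gamma+[0,1]^d$ and $G+[0,1]^d$, whose sum has volume $\#(\Gamma+G+\{0,1\}^d)$.
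\end{proof}

Fix $i<r$, and write $Z=F_i$, $d=d_i\ge1$ and $v=v_i$. If $i>0$, rescale so that $v=\ord_E$. For $\lambda\in\bN$, let $\fa_\lambda\subset\cO_X$ be the ideal sheaf of functions with $v\ge\lambda$. (If $i=0$, then $v$ is trivial and $\fa_\lambda=0$ for $\lambda>0$.) The ideal of $Z$ is $\fa_1$, and $\fa_1\fa_\lambda\subset\fa_{\lambda+1}$. So for $j\le i$ the sheaves
\[
\mathcal M_{j,\lambda}=\fa_\lambda\cO_{F_j}\big/\fa_{\lambda+1}\cO_{F_j}
\]
are coherent $\cO_Z$-modules. Let $z$ be a very general point of $Z$. Then $z\in U$, the variety $Z$ is smooth at $z$, and all the $\mathcal M_{j,\lambda}$ are free at $z$.

The integer $k_j$ was chosen before $Z$ and $v$ were known. It is therefore essential that the next estimate is uniform in $Z$ and $v$.

\begin{prop}
\label{prop:count}
For each $j\le i$ there are a basis $\mathcal B$ of $R_{k_j}(F_j)$ and integers $\lambda_s,b_s\ge0$, for $s\in\mathcal B$, such that each $s$ has a lift in $\fm_z^{b_s}\fa_{\lambda_s}+\fa_{\lambda_s+1}\subset\cO_{X,z}$, and
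\[
\frac1{k_jN_j}\sum_s\lambda_s\ge S_j(v),
\qquad
\frac1{k_jN_j}\sum_sb_s\ge(1-\varepsilon)^3\frac{d\,a_d}{d_j+1}.
\]
\end{prop}
\begin{proof}
Write $F=F_j$ and $h=h_j$.

\emph{Leading terms.} Every nonzero $g\in\cO_{X,z}$ satisfies $v(g)\le A(v)\mult_z g$, because a divisor of multiplicity at most $1$ at $z$ is lc at $z$ \cite[\S9.5]{Laz}. By Krull's intersection theorem, for each nonzero $s\in\cO_{F,z}$ there is thus a largest $\lambda=\lambda(s)$ with $s\in\fa_\lambda\cO_{F,z}$.

Choose local coordinates $w_1,\dots,w_d$ on $Z$ at $z$, and a basis $(\xi_{\lambda,c})_c$ of each stalk $(\mathcal M_{j,\lambda})_z$. The class of $s$ in $(\mathcal M_{j,\lambda(s)})_z$ is a nonzero power series in the terms $w^\beta\xi_{\lambda,c}$. Order all terms first by $\lambda$, then by $|\beta|$, then lexicographically by $\beta$, and finally by $c$. The \emph{leading term} of $s$ is the least term which occurs. If it is $w^\beta\xi_{\lambda,c}$, then the class of $s$ lies in $\fm_z^{|\beta|}\mathcal M_{j,\lambda}$. Hence $s$ has a lift in $\fm_z^{|\beta|}\fa_\lambda+\fa_{\lambda+1}$.

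By Gaussian elimination, $R_k(F)$ has exactly $\dim R_k(F)$ leading terms. Let $\mathcal B$ be a basis of $R_{k_j}(F)$ with distinct leading terms, and let $\lambda_s$ and $b_s=|\beta|$ be read off from the leading term of $s$. This basis is adapted to the filtration by $\lambda(\cdot)$, so it maximizes $\sum\lambda(s)$ among all bases. Since $\lambda(g|_F)\ge v(g)$ for nonzero $g\in V_j$, the first inequality follows.

\emph{Multiplication.} For $\alpha=(\lambda,c)$, let $\Gamma_k(\alpha)\subset\bN^d$ be the set of $\beta$ such that $w^\beta\xi_\alpha$ is a leading term of $R_k(F)$. Then $\sum_\alpha\#\Gamma_k(\alpha)=h(k)$ for $k\le k_j$. Let $G_k\subset\bN^d$ be the set of leading exponents of $R_k(Z)$, for the same monomial order. The restriction $R_{k'}(F)\to R_{k'}(Z)$ is onto, and the $\mathcal M_{j,\lambda}$ are free at $z$. Multiplying sections therefore gives
\[
\Gamma_k(\alpha)+G_{k'}\subset\Gamma_{k+k'}(\alpha).
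\]
Since $H$ is very ample, $G_1$ contains $0$ and the unit vectors, so $G_n\supset\{0,1\}^d$. As $p=l+n$, we obtain
\begin{equation}
\label{eq:incl}
\Gamma_k(\alpha)+G_l+\{0,1\}^d\subset\Gamma_{k+p}(\alpha).
\end{equation}

The degree of $Z$ is an integer which is at least $a_d^{\,d}$, hence at least $e_d$. A general linear projection maps $Z$ birationally onto a hypersurface of the same degree in $\bP^{d+1}$. The Hilbert function of that hypersurface gives
\[
\#G_l=\dim R_l(Z)\ge\sum_{\mu=0}^{e_d-1}\binom{l-\mu+d}{d}\ge\frac{e_d(l-e_d)^d}{d!}.
\]
By \eqref{eq:l}, $\rho(G_l)\ge\gamma:=(1-\varepsilon)a_dp$.

\emph{Summing over degrees.} Put
\[
\Phi(k)=\sum_\alpha\rho(\Gamma_k(\alpha))\,\#\Gamma_k(\alpha)=\frac1{d!}\sum_\alpha\rho(\Gamma_k(\alpha))^{d+1}.
\]
By \eqref{eq:incl} and Lemma \ref{lem:sets}, $\rho(\Gamma_{k+p}(\alpha))\ge\rho(\Gamma_k(\alpha))+\gamma$ whenever $\Gamma_k(\alpha)$ is nonempty. Since $(\rho+\gamma)^{d+1}\ge\rho^{d+1}+(d+1)\gamma\rho^d$, it follows that
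\[
\Phi(k+p)\ge\Phi(k)+(d+1)\gamma\,h(k)\qquad(k\le k_j).
\]
Add these inequalities for $k=0,p,\dots,(q_j-1)p$. By the first condition in \eqref{eq:k},
\[
\Phi(k_j)\ge(d+1)(1-\varepsilon)^2\,\frac{a_dk_jN_j}{d_j+1}.
\]
The first inequality of Lemma \ref{lem:sets} now gives
\[
\frac1{k_jN_j}\sum_sb_s\ge(1-\varepsilon)^2\frac{d\,a_d}{d_j+1}-\frac d{k_j}.
\]
By the second condition in \eqref{eq:k}, the term $d/k_j$ is at most $\varepsilon$ times the term before it. This proves the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:system}]
Keep the notation of \S\ref{ss:count}. We claim that for each rational $0<\theta\le1$ there is a valuation $u$ with centre $\{z\}$ such that
\begin{equation}
\label{eq:u}
A(u)=A(v)+d\theta,\qquad u(\fm_z)\ge\theta,\qquad u(\fa_\lambda)\ge\lambda\ \text{ for all }\lambda.
\end{equation}
If $i=0$, take $u=\theta\ord_z$. Otherwise realize $E$ as a smooth divisor on a smooth projective model $Y\to X$, and let $C$ be a component of the fibre of $E\to Z$ over $z$. Since $z$ is general in $Z$, the variety $C$ has codimension $d+1$ in $Y$ and lies in no component of $K_{Y/X}$ other than $E$. Choose regular parameters $y_0,\dots,y_d$ of $\cO_{Y,C}$, with $y_0$ an equation of $E$. The monomial valuation with weights $(1,\theta,\dots,\theta)$ satisfies \eqref{eq:u}.

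For all $j\le i$, take the bases and lifts of Proposition \ref{prop:count}. Choose $\theta$ so small that $\theta b_s\le1$ for all the finitely many $s$. By \eqref{eq:u}, the lift of $s$ has $u$-value at least $\lambda_s+\theta b_s$. By Proposition \ref{prop:lifts}, the divisor formed from these lifts is lc at $z$. Therefore
\[
A(v)+d\theta\ \ge\ \sum_{j\le i}t_jS_j(v)+\theta\,(1-\varepsilon)^3\,d\,a_d\sum_{j\le i}\frac{t_j}{d_j+1}.
\]
The first sum on the right is at least $A(v)$, by \eqref{eq:place}. Hence
\begin{equation}
\label{eq:key}
W_i:=\sum_{j\le i}\frac{t_j}{d_j+1}\le\frac{(1-\varepsilon)^{-3}}{a_{d_i}}\qquad(0\le i<r).
\end{equation}
Now sum by parts, with $W_{-1}=0$ and $d_r=0$:
\[
\sum_{j<r}t_j=\sum_{j<r}(d_j+1)(W_j-W_{j-1})=W_{r-1}+\sum_{i<r}(d_i-d_{i+1})W_i.
\]
Since the $a_k$ are nondecreasing,
\[
\frac1{a_{d_{r-1}}}\le\frac1{a_1},\qquad
\frac{d_i-d_{i+1}}{a_{d_i}}\le\sum_{d_{i+1}<k\le d_i}\frac1{a_k}.
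\]
So \eqref{eq:key} shows that $\cS_r$ has weight at most $(1-\varepsilon)^{-3}\sigma(a)$. This is less than $\tau$ if $\varepsilon$ was chosen small enough.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{An Optimality Theorem}
\label{sec:optimal}

One might hope to lower one of the coefficients $2,1,\dots,1$ in \eqref{eq:sigma} at the expense of the others, and so to cover new cases. This cannot be done.

\begin{thm}
Let $c_1,\dots,c_n$ be real numbers. Suppose that Theorem \ref{thm:main} holds in dimension $n$ with \eqref{eq:sigma} replaced by $\sum_dc_d/a_d<1$. Then $\sum_dc_d/a_d\ge\sigma(a)$ for every sequence $0<a_1\le\dots\le a_n$.
\end{thm}
\begin{proof}
Fix $1\le d\le n$ and an integer $N\ge1$. Let $X=\bP^d\times\bP^{n-d}$, with hyperplane classes $H_1,H_2$, and let $L=(d+1)(H_1+NH_2)$. The divisor $K_X+L$ is trivial on the factor $\bP^d$, so $|K_X+L|$ is not birational.

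Every subvariety $F$ of dimension $k$ has $L^k\cdot F\ge(d+1)^k$. If $k>d$, then $H_1^k=0$, and so
\[
L^k\cdot F\ge(d+1)^kN\,(H_1+H_2)^k\cdot F\ge(d+1)^kN.
\]
The degree hypotheses thus hold with $a_k=d+1$ for $k\le d$ and $a_k=(d+1)N^{1/n}$ for $k>d$. For this sequence we must have $\sum_kc_k/a_k\ge1$. Letting $N\to\infty$ gives $c_1+\dots+c_d\ge d+1$.

For an arbitrary nondecreasing sequence, put $x_d=1/a_d$ and $x_{n+1}=0$. Then
\[
\sum_dc_dx_d=\sum_d(c_1+\dots+c_d)(x_d-x_{d+1})\ge\sum_d(d+1)(x_d-x_{d+1})=\sigma(a).\qedhere
\]
\end{proof}

\section{Examples and Final Remarks}
\label{sec:examples}

We end by writing out some special cases of Theorem \ref{thm:main} and noting what it leaves open.

\begin{example}
Let $L$ be a nef integral divisor such that $|K_X+L|$ is not birational. If $n=2$ and $L^2\ge10$, then Corollary \ref{cor:uniform} gives a pencil with $L\cdot F\le2$. The Hodge index theorem forces $F^2=0$, so the pencil has no base points. This is Theorem \ref{thm:reider}, proved without vector bundles.

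If $n=3$, the choices $(a_1,a_2)=(4,4)$ and $(3,6)$ give two statements.
\begin{enumerate}
\item If $L^3\ge65$, then $X$ is fibred in curves with $L\cdot F\le3$, or in surfaces with $L^2\cdot F\le15$.
\item If $L^3\ge217$, then $X$ is fibred in curves with $L\cdot F\le2$, or in surfaces with $L^2\cdot F\le35$.
\end{enumerate}
\end{example}

\begin{example}
Let $X$ be of general type, with canonical model $X_0$ \cite{BCHM}. After blowing up, we may assume that there is a morphism $\pi\colon X\to X_0$. Then $K=\pi^*K_{X_0}$ is nef and big, $K^n=\operatorname{vol}(X)$, and $K_X-K$ is effective. For $m\ge2$, apply Theorem \ref{thm:main} with $L=(m-1)K$ and $M=(m-1)K_X$. If
\[
\operatorname{vol}(X)>\Bigl(\frac{n+1}{m-1}\Bigr)^n,
\]
then either $|mK_X|$ is birational, or $X$ has a fibration with
\[
0<d=\dim F<n\quad\text{and}\quad K^d\cdot F<\Bigl(\frac{n+1}{m-1}\Bigr)^d.
\]
No bound on the Cartier index of $K_{X_0}$ is needed. The case $m=n=2$ recovers the theorem of Bombieri and Reider that the bicanonical map of a minimal surface with $K^2\ge10$ is birational unless there is a pencil of curves of genus $2$.
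\end{example}

\begin{example}
Let $L$ be a nef and big integral divisor. All the degrees $L^d\cdot F$ are positive integers, so $|K_X+mL|$ is birational for $m\ge n+2$. This is the birational form of Fujita's very ampleness conjecture; we claim no priority for this special case.

Much smaller multiples suffice if the degrees grow with $d$. Suppose that $L^d\cdot F\ge d!$ for all fibres. Take $a_d=m\,(d!)^{1/d}$ and use $(d!)^{1/d}\ge d/e$ for $d\ge2$. We find that $|K_X+mL|$ is birational for all $m>2+e\log n$. The sum $\sum_d(d!)^{-1/d}$ which arises here is also the main term in the bound of \cite{WX} for convex bodies.
\end{example}

\begin{rem}
Our theorem concerns general points only. Reider's work also describes the failure of $|K_X+L|$ at special points of a surface, and we have not extended that part. Nor have we classified the exceptions. When $n\ge3$, the proof does not show that the fibration in Corollary \ref{cor:uniform} can be taken to be a morphism, and it would be interesting to know under what hypotheses it can.
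\end{rem}

\end{document}
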